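\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\VMO}{\mathrm{VMO}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Gehring's exponent and dimension distortion]{Gehring's exponent and sharp
dimension distortion for quasiconformal maps with slowly varying rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

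\begin{abstract}
Gehring conjectured in 1973 that a quasiconformal map in $\R^n$ with maximal
dilatation $K$ lies in $W^{1,p}_\loc$ for all $p<n/(1-K^{-1/(n-1)})$. The recent
sharp theorem for the outer dilatation gives only $p<n/(1-K^{-1})$. We prove
Gehring's conjecture in every dimension for all maps such that the rotation in
the polar decomposition of the differential has vanishing mean oscillation. No
regularity is assumed of the stretch factor. For gradients of convex functions
we also obtain the endpoint weak-type estimate and a best constant. As an
application, we find the optimal two-sided bounds for the distortion of
Hausdorff, box-counting and Assouad dimension in this class, with corresponding
bounds for the Assouad spectrum. For arbitrary rotation the conjecture remains
open.
\end{abstract}

\maketitle

\section{Introduction}

How far a quasiconformal map can change the dimension of a set depends on the
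integrability of its differential. This link was found by Gehring and
V\"ais\"al\"a \cite{GV,G73} for Hausdorff dimension. It was extended to
box-counting dimension by Kaufman \cite{Kau}, and to Assouad dimension and the
Assouad spectrum by Chrontsios Garitsis and Tyson \cite{CGT}. See \cite{Tys} for
a survey. Each of these estimates is stated in terms of an exponent of higher
integrability, and is explicit only when that exponent is known.

Let $f:\Omega\to\Omega'$ be a quasiconformal map between domains in $\R^n$,
$n\ge2$. Write $\lambda_1\ge\dots\ge\lambda_n>0$ for the singular values of $Df$
and $J_f$ for its determinant. The outer and inner dilatations are
\[
K_O(f)=\operatorname*{ess\,sup}\frac{\lambda_1^n}{J_f},\qquad
K_I(f)=\operatorname*{ess\,sup}\frac{J_f}{\lambda_n^n},
\]
and the larger of the two is the maximal dilatation. For $a>1$ the radial stretch
$|x|^{1/a-1}x$ has $K_O=a$ and $K_I=a^{n-1}$. It belongs to $W^{1,p}_\loc$
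exactly when $p<na/(a-1)$. Gehring conjectured that this example is extremal
\cite{G73,G86}: a map of maximal dilatation at most $K$ should belong to
$W^{1,p}_\loc$ for all $p$ smaller than
\[
p_*(n,K):=\frac{n}{1-K^{-1/(n-1)}}.
\]
Astala \cite{Ast} proved this for $n=2$.

The same example suggests the exponent $nK/(K-1)$ for maps with $K_O\le K$. This
is the form of the problem emphasized in \cite{CGT}, and it has just been solved.
Agazzi et al.\ \cite{Many} proved that the planar Burkholder function is
quasiconvex and announced consequences in even dimensions. The preprint
\cite{Outer} proves the weak-type estimate at $nK/(K-1)$ in $\R^n$.

For $n\ge3$, Gehring's own conjecture asks for much more. As $K\to1$, the
exponent $p_*$ is asymptotically $n-1$ times $nK/(K-1)$. As $K\to\infty$, its
excess over $n$ has order $K^{-1/(n-1)}$ rather than $K^{-1}$. The corresponding
exponents $p_I^{RH}$ and $p_I^{Sob}$ for the inner dilatation are introduced in
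\cite{CGT}, but are not determined there. As far as we know, Gehring's conjecture
was open for $n\ge3$ even for gradients of convex functions.

In this paper we prove the conjecture under a hypothesis on the rotation alone.
At almost every point there is a polar decomposition
\[
Df=R_fU_f,\qquad R_f\in SO(n),\qquad U_f=(Df^TDf)^{1/2}.
\]
We say that $f$ has {\it slowly varying rotation} if $R_f\in\VMO_\loc(\Omega)$.
All of the distortion of $f$ is carried by $U_f$, which is allowed to be merely
measurable.

The basic case is $R_f=I$, when $f$ is locally the gradient of a convex function.
We then call $f$ a {\it gradient map}. Such maps are studied in \cite{KM}, and
they are Kovalev's tool for lowering dimension in \cite{Kov}. They include the
radial stretch and the Cantor-type maps built from it.

We begin with the application. Here $\dim^\theta_{A,reg}$ is the regularized
Assouad spectrum, $\theta(t)=1/(1+t)$, and $1/0=\infty$.

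\begin{theorem}\label{th:dim}
Let $f:\Omega\to\Omega'$ be a quasiconformal map with slowly varying rotation.
Put $a=K_I(f)^{1/(n-1)}$ and $b=K_O(f)^{1/(n-1)}$, and let $E\subset\Omega$ be
compact. If $\dim$ denotes Hausdorff, upper box-counting or Assouad dimension,
then
\begin{equation}\label{eq:dim}
\frac1a\left(\frac1{\dim E}-\frac1n\right)\le\frac1{\dim f(E)}-\frac1n
\le b\left(\frac1{\dim E}-\frac1n\right).
\end{equation}
Both constants are optimal, already for gradient maps and self-similar sets.
Moreover, for $t>0$,
\begin{equation}\label{eq:spec}
\frac1a\left(\frac1{\dim^{\theta(t/a)}_{A,reg}E}-\frac1n\right)
\le\frac1{\dim^{\theta(t)}_{A,reg}f(E)}-\frac1n
\le b\left(\frac1{\dim^{\theta(bt)}_{A,reg}E}-\frac1n\right).
\end{equation}
\end{theorem}

The outer theorem gives \eqref{eq:dim} with $K_O(f)\ge a$ in place of $a$, and
$K_I(f)\ge b$ in place of $b$. Both $a$ and $b$ are at most the linear dilatation
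$H=\operatorname{ess\,sup}\lambda_1/\lambda_n$. Thus, in this class, Astala's
planar inequality holds in every dimension with the constant $H$.

Theorem \ref{th:dim} follows from our main result, in which only the inner
dilatation is prescribed.

\begin{theorem}\label{th:main}
Let $n\ge2$, $K\ge1$ and $n<p<p_*(n,K)$. There are $\eps,C>0$, depending only on
$n,K,p$, with the following property. Suppose that $f:\Omega\to\Omega'$ is
quasiconformal with $K_I(f)\le K$, and that $\|R_f\|_{\BMO(Q_0)}\le\eps$ for a
cube $Q_0\subset\Omega$. Then
\begin{equation}\label{eq:RH}
\left(\fint_Q|Df|^p\right)^{1/p}\le C\left(\fint_{2Q}|Df|^n\right)^{1/n}
\end{equation}
for every cube $Q$ with $2Q\subset\operatorname{int}Q_0$.

In particular, if $f$ has slowly varying rotation and $K_I(f)\le K$, then
$f\in W^{1,p}_\loc$ for every $p<p_*(n,K)$.
\end{theorem}

For gradient maps we can reach the endpoint and identify a best constant.

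\begin{theorem}\label{th:grad}
Let $f:\Omega\to\Omega'$ be a quasiconformal gradient map with
$K_I(f)\le K=a^{n-1}$, where $a>1$. Put $p_*=p_*(n,K)=na/(a-1)$.
\begin{itemize}
\item[(i)] If $Q$ is a cube with $4Q\subset\Omega$ and
$M=(\fint_{4Q}|Df|^n)^{1/n}$, then
\[
|\{x\in Q:|Df(x)|>s\}|\le C(n,K)\,(M/s)^{p_*}|Q|\qquad\text{for all }s>0.
\]
\item[(ii)] If $\Omega=\R^n$ and $f$ is the identity outside the unit ball $B$,
then
\[
\fint_B\lambda_{n-1}^{\,p-n}J_f\le\frac{n}{na-p(a-1)}
\qquad\text{for }n<p<p_*.
\]
Equality holds when $f(x)=|x|^{1/a-1}x$ in $B$.
\end{itemize}
\end{theorem}

The proofs rest on the following function of a symmetric matrix $A$ with
eigenvalues $\lambda_1\ge\dots\ge\lambda_n$:
\begin{equation}\label{eq:Bintro}
\cB_p(A)=\int_0^{\max\{\lambda_{n-1},0\}}t^{p-n-1}\det(A-tI)\,dt .
\end{equation}
Its integral over a compactly supported Hessian is nonpositive, because each
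local minimum of a suitable function forces a mountain pass. On the other hand,
$\cB_p$ is positive on all positive definite matrices of inner dilatation at most
$K$ precisely when $p<p_*(n,K)$.

The first of these facts belongs to a known circle of ideas. \v Sver\'ak
\cite{Sve} obtained quasiconvex functions of the Hessian by counting critical
points. The integral of a determinant over the set where the index is at most one
appears in Demailly's holomorphic Morse inequalities \cite{Dem}. Guerra
\cite{Gue} paired minima with saddles to treat the Burkholder function on
symmetric $2\times2$ matrices. Chen, Trudinger and Wang \cite{CTW} integrated
Morse inequalities in all dimensions in their work on maximum estimates. We
therefore claim no novelty for Lemma \ref{lem:morse}. Integration over the level
$t$ follows Baernstein and Montgomery-Smith \cite{BM}, and the use of commutators
follows \cite{CFL,IS}. Theorem \ref{th:grad}(ii) is modelled on the planar
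estimates of \cite{AIPS}. The new ingredients are the choice \eqref{eq:Bintro}
for $n\ge3$ and its exact relation to the inner dilatation, which is Lemma
\ref{lem:alg}.

We do not prove Gehring's conjecture for arbitrary rotation. Remark
\ref{rem:shear} explains where the method stops.

Section \ref{sec:back} collects background material. In Section \ref{sec:dim} we
deduce Theorem \ref{th:dim} from Theorem \ref{th:main} and construct the extremal
examples. Theorems \ref{th:main} and \ref{th:grad} are proved in Section
\ref{sec:proof}. Section \ref{sec:end} has further remarks and questions.

\section{Background}\label{sec:back}

Cubes are closed and parallel to the axes. The side length of $Q$ is $\ell(Q)$,
and $cQ$ is the concentric cube of side $c\ell(Q)$. We write $|A|$ for the
operator norm of a matrix and $g_Q=\fint_Qg$ for an average. The letters $C,c$
denote positive constants which may change from line to line.

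\subsection{Quasiconformal mappings}

A homeomorphism $f\in W^{1,n}_\loc(\Omega;\R^n)$ is quasiconformal if
$|Df|^n\le KJ_f$ almost everywhere for some $K$. Then $J_f>0$ almost everywhere,
and the change of variables formula holds. The inverse is quasiconformal, with
$K_I(f^{-1})=K_O(f)$. We also have $K_I\le K_O^{n-1}$ and $K_O\le K_I^{n-1}$. See
\cite{Vai}. Gehring's theorem \cite{G73} gives $f\in W^{1,q}_\loc$ for some $q>n$
depending only on $n$ and the dilatation.

\begin{proposition}\label{prop:qc}
Let $f:\Omega\to\Omega'$ be quasiconformal, let $a=K_I(f)^{1/(n-1)}$, and let
$F\subset\Omega$ be compact. There are $C>0$ and $s>1$ such that all sufficiently
small cubes $Q$ meeting $F$ satisfy
\begin{itemize}
\item[(i)] $(\diam f(2Q))^n\le C|f(Q)|$,
\item[(ii)] $(\fint_QJ_f^s)^{1/s}\le C\fint_QJ_f$,
\item[(iii)] $\diam f(Q)\le C\ell(Q)^{1/a}$.
\end{itemize}
In addition,
\begin{itemize}
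\item[(iv)] for all small $\rho>0$ and all $x\in F$ there is a cube $Q$ centered
at $x$ with $B(f(x),\rho)\subset f(Q)$ and $\diam f(Q)\le C\rho$. Its side tends
to zero with $\rho$, uniformly in $x$.
\end{itemize}
\end{proposition}

Parts (i) and (iv) follow from local quasisymmetry \cite[Theorem 11.14]{Hei}.
Part (ii) is in \cite{G73}. Part (iii) is the classical H\"older estimate
\cite[Chapter III]{Ric}.

We use Gehring's lemma in the following form \cite[Chapter V]{Gia}. Let $V$ be
open, $q>n$ and $0\le g\in L^q_\loc(V)$. If
$(\fint_Qg^q)^{1/q}\le C(\fint_{2Q}g^n)^{1/n}$ whenever $2Q\subset V$, then
$g\in L^{q+\delta}_\loc(V)$ for some $\delta>0$.

\subsection{Mean oscillation and singular integrals}\label{sub:bmo}

Put $\|g\|_{\BMO(Q_0)}=\sup_{Q\subset Q_0}\fint_Q|g-g_Q|$. We write
$g\in\VMO_\loc(\Omega)$ if, for each compact $F\subset\Omega$, the quantity
$\fint_Q|g-g_Q|$ tends to zero with $\ell(Q)$, uniformly over cubes meeting $F$.

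If $g$ is extended from $Q_0$ to $\R^n$ by repeated reflection in the faces, then
\begin{equation}\label{eq:ext}
\|g\|_{\BMO(\R^n)}\le C(n)\|g\|_{\BMO(Q_0)}.
\end{equation}
Indeed, a cube of side at most $\ell(Q_0)$ folds, with multiplicity at most
$2^n$, into a subcube of $Q_0$ of the same side. A larger cube is covered by
copies of $Q_0$ of comparable total volume.

Let $\cR_{jk}$ be the Fourier multiplier with symbol $\xi_j\xi_k/|\xi|^2$. It is
bounded on $L^q(\R^n)$ for $1<q<\infty$. The theorem of Coifman, Rochberg and
Weiss \cite{CRW} gives
\begin{equation}\label{eq:CRW}
\|\cR_{jk}(gv)-g\,\cR_{jk}v\|_q\le C(n,q)\|g\|_{\BMO(\R^n)}\|v\|_q .
\end{equation}
By interpolation, the constants stay bounded when $q$ ranges over a compact
subset of $(1,\infty)$.

The next lemma is a simple case of Reimann's theorem \cite{Rei}.

\begin{lemma}\label{lem:inverse}
If a quasiconformal map $f$ has slowly varying rotation, then so does $f^{-1}$.
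\end{lemma}

\begin{proof}
Since $(R_fU_f)^{-1}=R_f^T(R_fU_f^{-1}R_f^T)$, we have
$R_{f^{-1}}=R_f^T\circ f^{-1}$. Let $P$ be a small cube meeting a fixed compact
subset of $\Omega'$. Proposition \ref{prop:qc}(iv) gives a small cube $Q$ with
$P\subset f(Q)$ and $|f(Q)|\le C|P|$. Write $R=R_f$ and $s'=s/(s-1)$. By
Proposition \ref{prop:qc}(ii) and H\"older's inequality,
\[
\fint_P|R\circ f^{-1}-R_Q|\le\frac{C}{|f(Q)|}\int_Q|R-R_Q|\,J_f
\le C\left(\fint_Q|R-R_Q|^{s'}\right)^{1/s'}.
\]
Since $|R-R_Q|\le2$, the right side tends to zero uniformly as $\ell(P)\to0$.
\end{proof}

\subsection{Assouad dimension and the Assouad spectrum}

Let $N(F,r)$ be the least number of sets of diameter at most $r$ which cover $F$.
The Assouad dimension of $E$ is the infimum of those $\alpha>0$ for which
\begin{equation}\label{eq:hom}
N(E\cap B(x,\rho),r)\le C(\rho/r)^\alpha
\end{equation}
holds, with some constant $C$, for all $x\in E$ and $0<r\le\rho$. Requiring
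\eqref{eq:hom} only for $\rho<1$ and $r\le\rho^{1+t}$ defines
$\dim_{A,reg}^{\theta(t)}E$; see \cite{FY,CGT}. For compact $E$ it is enough to
consider small $\rho$. Replacing $r\le\rho^{1+t}$ by $r\le C\rho^{1+t}$ does not
change the value.

\section{Sharp distortion of dimension}\label{sec:dim}

In this section we assume Theorem \ref{th:main}. The covering argument below is
that of \cite{Kau,CGT}. We repeat it because the theorems of \cite{CGT} are
stated in terms of exponents for the class of all quasiconformal maps.

\begin{proof}[Proof of \eqref{eq:dim} and \eqref{eq:spec}]
By Lemma \ref{lem:inverse} it suffices to prove the left-hand inequalities. The
right-hand ones follow by applying these to $f^{-1}$, with $bt$ in place of $t$
in the case of the spectrum.

Let $\alpha_0$ be the relevant dimension of $E$. We may assume that $\alpha_0<n$.
Fix $\alpha\in(\alpha_0,n)$ and $p>n$ with $1-n/p<1/a$, and define $\beta$ by
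\[
\beta=\frac{p\alpha}{p-n+\alpha},\qquad\text{that is,}\qquad
\frac1\beta-\frac1n=\left(1-\frac np\right)\left(\frac1\alpha-\frac1n\right).
\]
Note that $\alpha\le\beta$. It is enough to show that the relevant dimension of
$f(E)$ is at most $\beta$. Theorem \ref{th:main} gives $f\in W^{1,p}_\loc$. For
Hausdorff and upper box-counting dimension the bound by $\beta$ holds for every
continuous map in $W^{1,p}_\loc$, by \cite{Kau}.

For the remaining cases let $x\in E$, let $\rho$ be small, and let $0<r\le\rho$.
Choose $Q$ as in Proposition \ref{prop:qc}(iv) and put $D=\diam f(Q)$, so that
$\rho\le D\le C\rho$. Since $Q$ is small, Theorem \ref{th:main} applies with
$Q_0=3Q$. Together with Proposition \ref{prop:qc}(i), it gives
\[
\int_Q|Df|^p\le C\ell(Q)^{n-p}|f(2Q)|^{p/n}\le C\ell(Q)^{n-p}D^p .
\]
Morrey's inequality states that $(\diam f(P))^p\le C\ell(P)^{p-n}\int_P|Df|^p$
for cubes $P$. Summing over the dyadic subcubes $P$ of $Q$ of generation $j$, we
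obtain
\begin{equation}\label{eq:gen}
\sum_P(\diam f(P))^p\le C2^{-j(p-n)}D^p .
\end{equation}

Let $m\ge0$ be the least integer with $\delta:=2^{-m\alpha/\beta}D\le r$. Then
$2^{m\alpha}\le C(\rho/r)^\beta$. We claim that $E$ meets at most $C2^{m\alpha}$
cubes of generation $m$. For Assouad dimension this is \eqref{eq:hom}. For the
spectrum we assume $r\le\rho^{1+t}$, and Proposition \ref{prop:qc}(iii) gives
\[
2^{-m}\le2^{-m\alpha/\beta}\le r/\rho\le\rho^t\le C\ell(Q)^{t/a}.
\]
So the scale $2^{-m}\ell(Q)$ is admissible for the parameter $\theta(t/a)$, and
the claim again follows from \eqref{eq:hom}.

By \eqref{eq:gen}, the number of cubes $P$ of generation at least $m$ with
$\diam f(P)>\delta$ is at most
\[
C2^{-m(p-n)}(D/\delta)^p=C2^{m\alpha}.
\]
Start from the cubes of generation $m$ which meet $E$, and keep subdividing any
cube whose image has diameter greater than $\delta$. The process stops with at
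most $C2^{m\alpha}$ cubes, and their images cover $f(E\cap Q)$. Hence
$N(f(E)\cap B(f(x),\rho),r)\le C(\rho/r)^\beta$, as required.
\end{proof}

The constants in \eqref{eq:dim} are optimal by the following version of Astala's
construction \cite{Ast}. This completes the proof of Theorem \ref{th:dim}.

\begin{example}
Fix $a>1$ and $0<d<n$, and let $N$ be large. Choose $N$ disjoint closed balls
$B(x_j,\rho)$ in the open unit ball, with $\rho=c(n)N^{-1/n}$. Put
$r=N^{-1/d}<\rho$ and $r'=r^{1/a}\rho^{1-1/a}<\rho$. Let $E$ and $E'$ be the
self-similar sets generated by the maps $\varphi_j(x)=x_j+rx$ and
$\varphi_j'(x)=x_j+r'x$, respectively.

Let $f_1$ be the identity outside the balls $B(x_j,\rho)$. Let it equal
$\varphi_j'\circ\varphi_j^{-1}$ on $B(x_j,r)$, and set
\[
f_1(x)=x_j+\left(\frac{|x-x_j|}{\rho}\right)^{1/a-1}(x-x_j)
\qquad\text{for }r\le|x-x_j|\le\rho .
\]
Define $f_{k+1}=\varphi_j'\circ f_k\circ\varphi_j^{-1}$ on $B(x_j,r)$ and
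$f_{k+1}=f_1$ elsewhere. Each $f_k$ is a bi-Lipschitz homeomorphism of $\R^n$.
Its differential is almost everywhere symmetric, with eigenvalues $(s,\dots,s)$
or $(s,\dots,s,s/a)$ for some $s>0$. Thus $f_k$ is the gradient of a convex
function, with $K_I(f_k)=a^{n-1}$ and $K_O(f_k)=a$.

The maps $f_k$ converge uniformly. By the convergence theorems in \cite{Vai},
the limit $f$ is quasiconformal with $K_I(f)\le a^{n-1}$ and $K_O(f)\le a$. It is
a gradient map, and $f(E)=E'$. Both sets satisfy the strong separation condition,
so all the dimensions in Theorem \ref{th:dim} equal the similarity dimension.
Therefore $\dim E=d$ and
\[
\frac1{\dim E'}-\frac1n=\frac{\log(1/r')}{\log N}-\frac1n
=\frac1a\left(\frac1d-\frac1n\right)+O\left(\frac1{\log N}\right).
\]
Letting $N\to\infty$ shows that the left inequality in \eqref{eq:dim} is optimal.
The inverse maps show that the right inequality is optimal.
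\end{example}

\section{Higher integrability}\label{sec:proof}

Let $\Sym_n$ be the space of real symmetric $n\times n$ matrices. In this section
$\lambda_1\ge\dots\ge\lambda_n$ denote the eigenvalues of $A\in\Sym_n$. For $t>0$
define
\[
\Phi_t(A)=(\lambda_n-t)\prod_{i=1}^{n-1}(\lambda_i-t)_+ .
\]
This equals $\det(A-tI)$ if $\lambda_{n-1}>t$, and is zero otherwise. For $p>n$
and $0<T\le\infty$ put
\[
\cB_{p,T}(A)=\int_0^Tt^{p-n-1}\Phi_t(A)\,dt .
\]
The function in \eqref{eq:Bintro} is $\cB_p=\cB_{p,\infty}$.

Let $A,A'\in\Sym_n$ and $L=\max\{|A|,|A'|\}$. Both $\Phi_t(A)$ and $\Phi_t(A')$
vanish when $t\ge L$. Each eigenvalue is a $1$-Lipschitz function of the matrix.
Hence
\begin{align}
|\Phi_t(A)-\Phi_t(A')|&\le n(2L)^{n-1}|A-A'|,\label{eq:lip1}\\
|\cB_{p,T}(A)-\cB_{p,T}(A')|&\le\frac{n2^{n-1}}{p-n}\,L^{p-1}|A-A'|.
\label{eq:lip2}
\end{align}

\subsection{Minima and mountain passes}

\begin{lemma}\label{lem:morse}
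Let $B$ be an open ball centered at the origin, let $\phi\in C_c^\infty(B)$, and
let $\tau\ge0$. Then for every $t>0$,
\[
\int_B\Phi_t(\tau I+D^2\phi)\le|B|\,\Phi_t(\tau I).
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $t\ne\tau$. Put
\[
\psi(x)=\phi(x)+\tfrac12(\tau-t)|x|^2,\qquad \psi_y(x)=\psi(x)-y\cdot x .
\]
The map $\nabla\psi:\R^n\to\R^n$ is proper. By Sard's theorem, for almost every
$y$ the function $\psi_y$ has finitely many critical points, all nondegenerate.
Let $m_k(y)$ be the number of critical points of index $k$ in $\R^n$, and let
$m_k^B(y)$ be the number of these in $B$.

The function $\Phi_t(\tau I+D^2\phi)$ equals $|\det D^2\psi|$ where $D^2\psi$ has
index $0$. It equals $-|\det D^2\psi|$ where the index is $1$, and it vanishes
elsewhere. The area formula for $\nabla\psi$ therefore gives
\begin{equation}\label{eq:area}
\int_B\Phi_t(\tau I+D^2\phi)\,dx=\int_{\R^n}\bigl(m_0^B(y)-m_1^B(y)\bigr)\,dy .
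\end{equation}

Suppose that $t>\tau$. Then $\psi_y\to-\infty$ at infinity. Choose $l$ smaller
than all critical values and put $X=\{\psi_y\le l\}$. The set $X$ is nonempty and
$\{\psi_y\ge l\}$ is compact. The Morse inequalities \cite[\S\S3 and 5]{Mil} for
the pair $(\R^n,X)$ give
\[
m_1(y)-m_0(y)\ge
\operatorname{rank}H_1(\R^n,X)-\operatorname{rank}H_0(\R^n,X)\ge0,
\]
because $H_0(\R^n,X)=0$. A critical point outside $B$ has index $n\ge2$. So the
right side of \eqref{eq:area} is at most $0=|B|\Phi_t(\tau I)$.

Suppose that $t<\tau$. Then $\psi_y\to+\infty$ at infinity, and the Morse
inequalities for $\R^n$ give $m_0(y)-m_1(y)\le1$. If $y\in(\tau-t)B$, there is no
critical point outside $B$. Otherwise there is exactly one, and it is a local
minimum. Thus $m_0^B-m_1^B$ is at most the indicator function of $(\tau-t)B$. The
right side of \eqref{eq:area} is then at most
$(\tau-t)^n|B|=|B|\Phi_t(\tau I)$.
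\end{proof}

\begin{lemma}\label{lem:hess}
Let $q>n$ and $g\in L^q(\R^n)$, and let $H$ be the matrix field with entries
$\cR_{jk}g$. Then $\int_{\R^n}\cB_q(H)\le0$.
\end{lemma}

\begin{proof}
If $g=\Delta\phi$ with $\phi\in C_c^\infty(\R^n)$, then $H=D^2\phi$. In this case
multiply the inequality of Lemma \ref{lem:morse}, with $\tau=0$, by $t^{q-n-1}$
and integrate in $t$.

Such functions $g$ are dense in $L^q$. Indeed, a function in $L^{q/(q-1)}$ which
annihilates them is harmonic, and hence zero. The general case follows from
\eqref{eq:lip2} and the boundedness of $\cR_{jk}$ on $L^q$.
\end{proof}

\subsection{The algebraic inequality}

For positive definite $A$ let
\[
h(A)=\left(\frac1{n-1}\sum_{i=1}^{n-1}\frac1{\lambda_i}\right)^{-1}
\]
be the harmonic mean of its $n-1$ largest eigenvalues. Put
$\omega_p=\int_0^1t^{p-n-1}(1-t)^{n-1}\,dt$.

\begin{lemma}\label{lem:alg}
Let $A\in\Sym_n$ be positive definite with $h(A)\le a\lambda_n$. If $p>n$ and
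$a(1-n/p)\le1$, then
\begin{equation}\label{eq:alg}
\cB_p(A)\ge\omega_p\left(1-a\Bigl(1-\frac np\Bigr)\right)
\lambda_{n-1}^{\,p-n}\det A .
\end{equation}
The hypothesis $h(A)\le a\lambda_n$ holds whenever
$\det A\le a^{n-1}\lambda_n^n$.
\end{lemma}

\begin{proof}
Put $\gamma=p-n$ and $P(t)=\prod_{i<n}(\lambda_i-t)$. All integrals below are
over $(0,\lambda_{n-1})$. Define
\[
Z_0=\int t^{\gamma-1}P\,dt,\qquad Z_1=\int t^{\gamma}P\,dt,\qquad
w_i=\int\frac{t^\gamma P}{\lambda_i-t}\,dt\quad(i<n).
\]
Then $\cB_p(A)=\lambda_nZ_0-Z_1$.

The functions $t^\gamma P$ and $t^{\gamma+1}P$ vanish at both endpoints, and
$-P'=\sum_{i<n}P/(\lambda_i-t)$. Integration by parts gives
\[
\gamma Z_0=\sum_{i<n}w_i,\qquad
(\gamma+1)Z_1=\sum_{i<n}\int\frac{t^{\gamma+1}P}{\lambda_i-t}\,dt
=\sum_{i<n}(\lambda_iw_i-Z_1).
\]
The second identity says that $pZ_1=\sum_{i<n}\lambda_iw_i$.

Now
\[
\lambda_iw_i=\int\frac{t^\gamma P}{1-t/\lambda_i}\,dt ,
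\]
so the sequences $(\lambda_iw_i)$ and $(1/\lambda_i)$ are both nondecreasing in
$i$. By Chebyshev's sum inequality,
\[
\gamma Z_0=\sum_{i<n}\frac{\lambda_iw_i}{\lambda_i}
\ge\frac1{n-1}\sum_{i<n}\frac1{\lambda_i}\sum_{i<n}\lambda_iw_i
=\frac{pZ_1}{h(A)} .
\]
Therefore
\[
\cB_p(A)\ge\left(\lambda_n-\frac\gamma p\,h(A)\right)Z_0
\ge\left(1-\frac{a\gamma}p\right)\lambda_nZ_0 .
\]
Since $\lambda_i-t\ge\lambda_i(1-t/\lambda_{n-1})$ for $i<n$, we also have
$Z_0\ge\omega_p\lambda_{n-1}^\gamma\prod_{i<n}\lambda_i$. This proves
\eqref{eq:alg}.

The last assertion holds because the harmonic mean is at most the geometric mean:
$h(A)\le(\det A/\lambda_n)^{1/(n-1)}$.
\end{proof}

For $A=\operatorname{diag}(1,\dots,1,1/a)$ every step above is an equality. So
the range of $p$ in Lemma \ref{lem:alg} cannot be enlarged.

\subsection{Proof of Theorem \ref{th:main}}

Write $K=a^{n-1}$, so that $a(1-n/p)<1$. Using Gehring's theorem, fix
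$q_0\in(n,p]$ such that every quasiconformal map with $K_I\le K$ lies in
$W^{1,q_0}_\loc$. All constants in this proof depend only on $n$, $K$ and $p$. In
particular, they are uniform in $q\in[q_0,p]$.

A positive definite matrix with $\det A\le K\lambda_n^n$ satisfies
$\lambda_1\le K\lambda_n$. Lemma \ref{lem:alg} thus gives
\begin{equation}\label{eq:coer}
\cB_q(A)\ge c|A|^q\qquad(q_0\le q\le p)
\end{equation}
for every such matrix. This also holds for $A=0$.

\smallskip
\noindent{\it Step 1: an a priori estimate.} Let $q\in[q_0,p]$ and suppose that
$f\in W^{1,q}_\loc(\operatorname{int}Q_0)$. We show that, if $\eps$ is small,
then \eqref{eq:RH} holds with $q$ in place of $p$.

Extend $R=R_f$ from $Q_0$ to $\R^n$ by reflection. The extension takes values in
$SO(n)$, and by \eqref{eq:ext} its $\BMO$ norm is at most $C\eps$. Let
$2Q\subset\operatorname{int}Q_0$. Choose $\eta\in C_c^\infty(\operatorname{int}2Q)$
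with $0\le\eta\le1$, $\eta=1$ on $Q$ and $|\nabla\eta|\le C/\ell(Q)$. Define
\[
F=\eta\,(f-f_{2Q}),\qquad S=\eta\,U_f,\qquad G=(f-f_{2Q})\otimes\nabla\eta,
\]
all extended by zero. Then $DF=RS+G$. The field $S$ is symmetric and satisfies
\eqref{eq:coer} almost everywhere.

We approximate $S$ by a Hessian. For a matrix field $M$ put
$(\Pi M)_{ij}=\sum_k\cR_{jk}M_{ik}$. Then $\Pi(DF)=DF$. Since $S=R^TDF-R^TG$, the
field $Y=\Pi S-S$ can be written as
\[
Y=\bigl(\Pi(R^TDF)-R^T\Pi(DF)\bigr)-\Pi(R^TG)+R^TG .
\]
By \eqref{eq:CRW},
\[
\|Y\|_q\le C\eps\|DF\|_q+C\|G\|_q\le C\eps\|S\|_q+C\|G\|_q ,
\]
where we assume $\eps\le1$. Set $H=\Pi\bigl((\Pi S)^T\bigr)$. Comparing symbols
shows that
\[
H_{ij}=\cR_{ij}g,\qquad g=\sum_{k,l}\cR_{kl}S_{kl}\in L^q(\R^n).
\]
Because $S$ is symmetric, $H=\Pi(S+Y^T)=S+Y+\Pi(Y^T)$. Hence
\begin{equation}\label{eq:close}
\|H-S\|_q\le C\eps\|S\|_q+C\|G\|_q .
\end{equation}

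Lemma \ref{lem:hess} gives $\int\cB_q(H)\le0$. Combining this with
\eqref{eq:coer}, \eqref{eq:lip2} and H\"older's inequality, we find
\[
c\|S\|_q^q\le\int\bigl(\cB_q(S)-\cB_q(H)\bigr)
\le C\bigl(\|S\|_q+\|H-S\|_q\bigr)^{q-1}\|H-S\|_q .
\]
It follows that $\|S\|_q\le C\|H-S\|_q$. Insert \eqref{eq:close} and fix $\eps$
so small that the term containing $\|S\|_q$ can be absorbed. This is legitimate
because $\|S\|_q<\infty$. We obtain $\|S\|_q\le C\|G\|_q$.

Finally, $|S|=|Df|$ on $Q$, and the Sobolev--Poincar\'e inequality gives
\[
\|G\|_q\le\frac{C}{\ell(Q)}\|f-f_{2Q}\|_{L^q(2Q)}
\le C|Q|^{1/q}\left(\fint_{2Q}|Df|^n\right)^{1/n}.
\]
This proves the estimate.

\smallskip
\noindent{\it Step 2: removing the a priori assumption.} Let $\bar q$ be the
supremum of those $q\in[q_0,p]$ for which
$f\in W^{1,q}_\loc(\operatorname{int}Q_0)$. The constant in Step 1 does not
depend on $q$. By Fatou's lemma, \eqref{eq:RH} therefore holds with exponent
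$\bar q$. In particular $f\in W^{1,\bar q}_\loc(\operatorname{int}Q_0)$. By
Gehring's lemma, $f\in W^{1,\bar q+\delta}_\loc(\operatorname{int}Q_0)$ for some
$\delta>0$. Hence $\bar q=p$, and \eqref{eq:RH} is proved.

If $R_f\in\VMO_\loc(\Omega)$, then every point of $\Omega$ is the center of a
cube $Q_0$ with $\|R_f\|_{\BMO(Q_0)}\le\eps$. This gives the last assertion of
the theorem. \qed

\subsection{Proof of Theorem \ref{th:grad}}

(i) Put $p=p_*$. Let $A$ be positive definite with $\det A\le K\lambda_n^n$.
Lemma \ref{lem:alg} gives $\cB_p(A)\ge0$. The function $t\mapsto\Phi_t(A)$ is
nonnegative for $t\le\lambda_n$ and nonpositive for $t\ge\lambda_n$. So
$T\mapsto\cB_{p,T}(A)$ first increases from $0$ and then decreases to
$\cB_p(A)$. Consequently
\begin{equation}\label{eq:trunc}
\cB_{p,T}(A)\ge0\ \text{ for all }T,\qquad
\cB_{p,T}(A)\ge\frac{T^p}{p-n}\ \text{ if }|A|>2KT .
\end{equation}
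For the second assertion, note that $|A|>2KT$ implies $\lambda_n>2T$. Then
$\Phi_t(A)\ge T^n$ for $t\le T$.

Choose $q\in(n,p)$ with $q\ge p-1$. Since $R_f=I$, Theorem \ref{th:main} gives
$(\fint_{2Q}|Df|^q)^{1/q}\le CM$. By Morrey's inequality,
$\diam f(2Q)\le CM\ell(Q)$. Let $x_0$ be the center of $Q$. On $2Q$ write
$f-f(x_0)=\nabla u$ with $u(x_0)=0$. Then $|\nabla u|\le CM\ell(Q)$ and
$|u|\le CM\ell(Q)^2$ there.

Take $\eta$ as in Step 1, with also $|D^2\eta|\le C/\ell(Q)^2$, and put
$\phi=\eta u$. This is a compactly supported function in $W^{2,n}(\R^n)$, and
$|D^2\phi-\eta Df|\le CM$. By \eqref{eq:lip1} and mollification, Lemma
\ref{lem:morse} with $\tau=0$ applies to $\phi$. Integrating over $t\in(0,T)$, we
get $\int\cB_{p,T}(D^2\phi)\le0$ for every finite $T$. By \eqref{eq:lip2} and the
choice of $q$,
\[
\int_{2Q}\cB_{p,T}(\eta Df)\le C\int_{2Q}(|Df|+M)^{p-1}M\le CM^p|Q| .
\]
Now \eqref{eq:trunc} gives $T^p\,|\{x\in Q:|Df|>2KT\}|\le CM^p|Q|$, which is (i).

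(ii) Write $f(x)=x+\nabla\phi(x)$, where $\phi$ vanishes outside $B$. Theorem
\ref{th:main} gives $\phi\in W^{2,p}(\R^n)$. By dilation and mollification,
$\phi$ is a limit in $W^{2,p}$ of functions in $C_c^\infty(B)$. Apply Lemma
\ref{lem:morse} with $\tau=1$ to these functions and integrate in $t$. Passing to
the limit by \eqref{eq:lip2}, we obtain
\[
\fint_B\cB_p(Df)\le\cB_p(I)=\int_0^1t^{p-n-1}(1-t)^n\,dt=\frac np\,\omega_p .
\]
Together with \eqref{eq:alg}, this gives
\[
\fint_B\lambda_{n-1}^{\,p-n}J_f\le\frac{n/p}{1-a(1-n/p)}=\frac n{na-p(a-1)} .
\]
For the radial stretch the integrand is $a^{-1}|x|^{p(1/a-1)}$, and its average
over $B$ equals the right side. \qed

\section{Concluding remarks and open questions}\label{sec:end}

\begin{remark}
The dilatation enters the exponent only through the inequality
$h(U_f)\le a\lambda_n$. Hence the proof shows that any quasiconformal map with
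slowly varying rotation which satisfies this inequality almost everywhere lies in
$W^{1,p}_\loc$ for all $p<na/(a-1)$. This can be far better than $p_*$.

For example, let $n\ge3$ and suppose that $\lambda_{n-1}=\lambda_n$ almost
everywhere. Then $h(U_f)\le\frac{n-1}{1}\lambda_{n-1}=(n-1)\lambda_n$. So
$f\in W^{1,p}_\loc$ for all $p<n(n-1)/(n-2)$, however large the dilatation is.
\end{remark}

\begin{remark}\label{rem:shear}
For a matrix $A$ with positive determinant, put $U(A)=(A^TA)^{1/2}$. The function
$A\mapsto\cB_p(U(A))$ cannot be used to treat arbitrary rotation, because it is
not concave along rank-one lines. To see this, take $n=3$ and $p>3$, and consider
\[
A_s=\begin{pmatrix}1&s&0\\0&1&0\\0&0&r\end{pmatrix},\qquad r=\frac{p-3}p .
\]
For small $s$ the singular values satisfy $\lambda_1\lambda_2=1$,
$\lambda_1+\lambda_2=\sqrt{4+s^2}$ and $\lambda_3=r$. Therefore
\[
\cB_p(U(A_s))=\cB_p(A_0)+\frac{s^2}4\left(\frac1{p-1}-\frac r{p-2}\right)
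+O(|s|^3),
\]
and the coefficient of $s^2$ is positive. The inner dilatation is constant along
this line, while the harmonic mean $h$ is not. Such area-preserving shears are
not available to gradient maps, and a proof of the full conjecture would have to
take them into account.
\end{remark}

By Theorem \ref{th:main}, a counterexample to Gehring's conjecture must have a
rotation whose mean oscillation stays bounded away from zero on some arbitrarily
small cubes.

\begin{question}
Does \eqref{eq:RH} hold for all $p<p_*(n,K)$ with no hypothesis on $R_f$? Does it
hold at least for $p<nH/(H-1)$, where $H$ is the linear dilatation of $f$?
\end{question}

\begin{question}
Let $f$ be a quasiconformal gradient map with $K_I(f)=a^{n-1}$. Let $0<d<n$ and
$1/d'-1/n=(1/d-1/n)/a$. Does $\mathcal H^d(E)=0$ imply
$\mathcal H^{d'}(f(E))=0$?
\end{question}

\end{document}
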